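# Near-polynomial χ-boundedness for excluding any path

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every fixed $t$, every graph with clique number $\omega$ and no induced $t$-vertex path has chromatic number at most $\omega^{(\log\omega)^{o(1)}}$. For $t\ge7$ all previous bounds were exponential in $\omega$, and for $t=6$ the best was $\omega^{O(\log\omega)}$. We also prove an analogue of the Alon–Pach–Solymosi substitution theorem for polynomial χ-boundedness in graphs with no long induced path. Both results follow from a transference theorem: such a graph contains an approximate blow-up of a graph of large chromatic number, at polynomial cost.

## 1. Introduction

Graphs are finite and simple, and logarithms are to base 2. We write $P_t$ for the $t$-vertex path. A graph is *$H$-free* if it has no induced subgraph isomorphic to $H$.

Nguyen [12] recently proved the Erdős–Hajnal conjecture for paths: every $n$-vertex $P_t$-free graph has a clique or stable set of size $n^{c(t)}$, where $c(t)>0$. Huang, Zhou and Zhou [8] gave an independent proof.

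Behind this theorem lies a stronger conjecture, that $P_t$-free graphs satisfy $\chi\le\omega^{d(t)}$. This is the path case of the polynomial Gyárfás–Sumner conjecture. The question goes back to Gyárfás [6], and was asked for all $t$ by Esperet, Lemoine, Maffray and Morel [3]. For $t\le4$ the graphs are perfect. For larger $t$, the best known bounds were as follows.

- For $t=5$, Nguyen [11] proved a polynomial bound, improving a quasi-polynomial bound of Scott, Seymour and Spirkl [16].
- For $t=6$, Huang, Zhou and Zhou [7] proved $\chi\le\omega^{109\log\omega}$.
- For $t\ge7$, only exponential bounds were known. Gyárfás [6] proved $\chi\le(t-1)^{\omega-1}$, and the base was improved by Gravier, Hoàng and Maffray [5] and by Oum [15].

We prove a near-polynomial bound for every path.

**Theorem 1.1.** *Let $t\ge4$. Every $P_t$-free graph $G$ with clique number $\omega\ge2$ satisfies $\chi(G)\le\omega^{d}$, where*
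$$d=\min\left\{3t^2\log\omega,\ \ 6t^4\cdot 4^{\sqrt{\log(2t)\,\log\log\omega}}\right\}.$$
*In particular, for fixed $t$ we have $\chi(G)\le\omega^{(\log\omega)^{o(1)}}=2^{(\log\omega)^{1+o(1)}}$.*

For example, for fixed $\varepsilon>0$, an $n$-vertex $P_t$-free graph with $\omega\le2^{(\log n)^{1-\varepsilon}}$ has a stable set of size $n^{1-o(1)}$. The exponential bounds give this only for $\omega=o(\log n)$. We do not obtain a constant exponent, so the polynomial conjecture remains open, and Theorem 1.1 does not imply the Erdős–Hajnal theorem of [12].

We do obtain polynomial bounds when a second graph is excluded. Call $H$ *$t$-good* if the class of $\{P_t,H\}$-free graphs is polynomially χ-bounded. *Substituting* $H_2$ for a vertex $v$ of $H_1$ means replacing $v$ by a copy of $H_2$ that is complete to the neighbours of $v$. The next result is an analogue of the theorem of Alon, Pach and Solymosi [1].

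**Theorem 1.2.** *Let $t\ge4$. If $H_1$ and $H_2$ are $t$-good, then so is every graph obtained by substituting $H_2$ for a vertex of $H_1$.*

Both two-vertex graphs are $t$-good, so every cograph is $t$-good for every $t$. This was known for complete multipartite graphs (see Nguyen and Oum [13]). The path $P_5$ is $t$-good by [11]. So is the bull, since every hereditary χ-bounded class of bull-free graphs is polynomially χ-bounded [2, 9]. Hence every graph built by substitution from induced subgraphs of $P_5$ and the bull is $t$-good.

### The transference theorem

For $X\subseteq V(G)$, write $\chi(X)=\chi(G[X])$, with $\chi(\emptyset)=0$. Two sets *touch* if they intersect or there is an edge between them. Otherwise they are *anticomplete*. A vertex $v$ is *$\tau$-dense* to $X$ if $\chi(X\setminus N(v))\le\tau$.

A *$(\tau,w)$-model* of a graph $\Pi$ in $G$ consists of a linear order on $V(\Pi)$ and pairwise disjoint sets $C_x\subseteq V(G)$, for $x\in V(\Pi)$, such that:

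- $\chi(C_x)\ge w$ for every $x$;
- if $x<y$ are nonadjacent, then $C_x$ and $C_y$ are anticomplete;
- if $x<y$ are adjacent, then the set of vertices of $C_x$ that are not $\tau$-dense to $C_y$ has chromatic number at most $2\tau$.

**Theorem 1.3.** *Let $t\ge4$, $\omega\ge2$ and $K,\Lambda,\sigma\ge1$ be integers. Let $G$ be a $P_t$-free graph with clique number at most $\omega$ and*
$$\chi(G)>\left(6\Lambda K^2\omega^{2t-4}\right)^t\sigma .$$
*Then, for some $\tau\ge\sigma$, the graph $G$ contains a $(\tau,\Lambda\tau)$-model of a graph $\Pi$ with $\chi(\Pi)>K$.*

For large $\Lambda$, the graph $\Pi$ is itself $P_t$-free. So a bound for small clique number produces a clique in $\Pi$, and this clique splits the clique number of $G$ into many parts.

**Credit for ideas.** Our induction uses the Gyárfás path argument [6] in the "splitting paths" form of [12]. Models are chromatic analogues of the pure blockades used there. Measuring density by chromatic number follows [10, 11]. Near-polynomial bounds obtained by recursion across scales appear in the work of Fox, Pach and Suk [4] and of Nguyen, Scott and Seymour [14].

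The main new ingredient is the colouring lemma in Section 4. It replaces the counting arguments of [12], which are not available for chromatic number. Apart from the finiteness given by Gyárfás's bound, the proofs of the three theorems are self-contained.

## 2. Deducing Theorems 1.1 and 1.2

A model of $\Pi$ restricts to a model of each induced subgraph of $\Pi$.

**Lemma 2.1.** *Let $(C_x)$ be a $(\tau,w)$-model of $\Pi$ in $G$. For each $x\in V(\Pi)$, let $J_x$ be a graph with at least one vertex, and put $n=\sum_x|V(J_x)|$. Let $s\ge0$ satisfy $w>s+3n\tau$. Suppose that, for each $x$, every subset of $C_x$ with chromatic number greater than $s$ contains an induced copy of $J_x$. Then $G$ contains an induced copy of the graph obtained from $\Pi$ by substituting $J_x$ for $x$, for all $x$.*

*Proof.* We choose a copy of $J_x$ in $C_x$, following the order of the model. At step $x$, delete from $C_x$:

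1. for each neighbour $y>x$ of $x$, the vertices that are not $\tau$-dense to $C_y$;
2. for each neighbour $y<x$ of $x$ and each vertex $v$ chosen in $C_y$, the non-neighbours of $v$.

Each set of the first kind has chromatic number at most $2\tau$. Each set of the second kind has chromatic number at most $\tau$, because $v$ survived the first deletion at step $y$. So what remains has chromatic number at least $w-3n\tau>s$, and contains a copy of $J_x$. The chosen copies induce the required graph. ∎

Taking $s=0$ and every $J_x$ to be a single vertex gives the following.

**Corollary 2.2.** *If $G$ contains a $(\tau,\Lambda\tau)$-model of $\Pi$, with $\tau>0$, then every induced subgraph of $\Pi$ with fewer than $\Lambda/3$ vertices is isomorphic to an induced subgraph of $G$.*

Fix $t\ge4$. Let $F(\omega)$ be the maximum chromatic number of a $P_t$-free graph with clique number at most $\omega$. It is finite by [6], it is nondecreasing, and $F(1)=1$.

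**Proposition 2.3.** *For all integers $2\le k\le\omega$,*
$$F(\omega)\le F(k-1)^{2t}\,\omega^{3t^2}\,F(\lfloor\omega/k\rfloor).$$

*Proof, assuming Theorem 1.3.* Put
$$K=F(k-1),\qquad \sigma=F(\lfloor\omega/k\rfloor),\qquad \Lambda=2t\omega .$$
Then $\Lambda>3t$ and $\Lambda>6\omega+1$. Since $12t\le2^{t+3}$, we also have $6\Lambda K^2\omega^{2t-4}\le K^2\omega^{3t}$.

Suppose that a $P_t$-free graph $G$ with clique number at most $\omega$ violates the stated bound. By Theorem 1.3, it contains a $(\tau,\Lambda\tau)$-model of some $\Pi$, with $\tau\ge\sigma$ and $\chi(\Pi)>F(k-1)$. By Corollary 2.2, $\Pi$ is $P_t$-free, so it has a clique of size $k$.

Apply Lemma 2.1 to this clique, with $s=\sigma$ and each $J_x$ a complete graph on $\lfloor\omega/k\rfloor+1$ vertices. Here $n\le\omega+k\le2\omega$, so $s+3n\tau\le(6\omega+1)\tau<\Lambda\tau$. We obtain a clique in $G$ with more than $\omega$ vertices, a contradiction. ∎

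*Proof of Theorem 1.1.* Taking $k=2$ gives $F(\omega)\le\omega^{3t^2}F(\lfloor\omega/2\rfloor)$. Iterating, $F(\omega)\le\omega^{3t^2\log\omega}$. This proves the first bound, and also the second when $\omega=2$.

Put $g(m)=\log F(2^m)$ for integers $m\ge0$, and $\varphi(m)=g(m)/m$ for $m\ge1$. For $1\le j\le m$, Proposition 2.3 with $k=2^j$ gives
$$g(m)\le2t\,g(j)+3t^2m+g(m-j).$$
If $j$ divides $m$, then iterating this $m/j$ times yields
$$\varphi(m)\le2t\,\varphi(j)+3t^2\,m/j.\tag{1}$$
Let $m_i=(2t)^{i(i+1)/2}$, so that $m_i/m_{i-1}=(2t)^i$. Since $\varphi(1)\le3t^2$, induction using (1) shows that
$$\varphi(m_i)\le3t^2(i+1)(2t)^i\qquad(i\ge0).$$

Now let $\omega\ge3$. Choose $i\ge1$ with $m_{i-1}<\log\omega\le m_i$, and let $m$ be the least multiple of $m_{i-1}$ with $m\ge\log\omega$. Then $m\le m_i$ and $m\le2\log\omega$. By (1) with $j=m_{i-1}$,
$$\frac{\log F(\omega)}{\log\omega}\le2\varphi(m)\le6t^2(i+1)(2t)^i\le6t^2(2t)^{4i/3}\le 6t^4(2t)^{4(i-1)/3}.$$
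Here we used $i+1\le2^i\le(2t)^{i/3}$ and $(2t)^{4/3}\le t^2$.

From $m_{i-1}<\log\omega$ we get $(i-1)^2\log(2t)\le2\log\log\omega$. Since $\frac43\sqrt2<2$, it follows that $(2t)^{4(i-1)/3}\le4^{\sqrt{\log(2t)\log\log\omega}}$. This proves the second bound. ∎

*Proof of Theorem 1.2, assuming Theorem 1.3.* Let $H$ be obtained by substituting $H_2$ for the vertex $v$ of $H_1$. Choose an integer $d\ge1$ such that, for $i=1,2$ and all $\omega\ge2$, every $\{P_t,H_i\}$-free graph with clique number at most $\omega$ is $\omega^d$-colourable.

Let $G$ be $\{P_t,H\}$-free, with clique number $\omega\ge2$. Put $K=\sigma=\omega^d$ and $\Lambda=3(|V(H)|+t+\omega)$.

Suppose that $G$ contains a model as in Theorem 1.3. By Corollary 2.2, $\Pi$ is $P_t$-free and has clique number at most $\omega$. Since $\chi(\Pi)>\omega^d$, it contains an induced copy of $H_1$. Apply Lemma 2.1 to this copy, with $s=\sigma$, with $J_v=H_2$, and with every other $J_x$ a single vertex. This gives an induced copy of $H$ in $G$, a contradiction.

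Hence $\chi(G)\le(6\Lambda K^2\omega^{2t-4})^t\sigma$, which is a polynomial in $\omega$. ∎

## 3. Closed sets and pockets

The rest of the paper proves Theorem 1.3 in contrapositive form. Fix $t,\omega,K,\Lambda,\sigma$ as in the theorem, and a $P_t$-free graph $G$ with clique number at most $\omega$. Assume:

> **(∗)** For every $\tau\ge\sigma$, every graph that has a $(\tau,\Lambda\tau)$-model in $G$ is $K$-colourable.

Put
$$L=\omega^{t-2},\qquad\lambda=2\Lambda L,\qquad\theta=6\Lambda K^2L^2 .$$
We must prove that $\chi(G)\le\theta^t\sigma$.

### Closed sets

Let $Y\subseteq B\subseteq V(G)$ and $r\ge2$. We say that $Y$ is *$r$-closed in $B$* if there is no induced $r$-vertex path with one end in $B\setminus Y$ and all its other vertices in $Y$.

**Lemma 3.1.** *Let $r\ge2$ and $Z\subseteq Y\subseteq B$.*

1. *If $Z$ is $r$-closed in $Y$, and $Y$ is $r$-closed in $B$, then $Z$ is $r$-closed in $B$.*
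2. *An $r$-closed set is $(r+1)$-closed. The vertex set of a component of $G[Y]$ is $r$-closed in $Y$.*
3. *If $Y$ is $(r+1)$-closed in $B$ and $v\in B\setminus Y$, then $Y\setminus N(v)$ is $r$-closed in $Y$.*

*Proof.* The first two parts are immediate. For the third, consider an induced $r$-vertex path with one end in $Y\cap N(v)$ and all other vertices in $Y\setminus N(v)$. Adding $v$ would give a forbidden path on $r+1$ vertices. ∎

### Pockets

For $Y\subseteq B$, let $N_B(Y)$ be the set of vertices of $B\setminus Y$ with a neighbour in $Y$, and put $N_B[Y]=Y\cup N_B(Y)$.

A *$\tau$-pocket of $B$* is a pair $(Y,M)$ with $M\subseteq Y\subseteq B$ such that:

- $G[Y]$ is connected;
- $\chi(M)\ge\lambda\tau$;
- every vertex of $N_B(Y)$ is $\tau$-dense to $M$.

Thus a pocket is an approximate module: every outside vertex of $B$ that has a neighbour in $Y$ sees almost all of $M$.

**Lemma 3.2.** *Let $(Y,M)$ be a $\tau$-pocket of $B$, and let $Z\subseteq B$ induce a connected graph.*

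1. *If $Z$ touches $Y$ and $Z\not\subseteq Y$, then $\chi(M\setminus N_B[Z])\le\tau$.*
2. *If $\chi(M\cap Z)>\tau$, then $G[Z\cup Y]$ is connected and $N_B(Z\cup Y)\subseteq N_B(Z)$.*

*Proof.* In the first part, $Z$ contains a vertex $v$ of $N_B(Y)$. This vertex is $\tau$-dense to $M$, and $M\cap N(v)\subseteq N_B[Z]$.

In the second part, $Y$ and $Z$ intersect, so their union is connected. Every vertex of $N_B(Y)$ is $\tau$-dense to $M$, and so has a neighbour in $M\cap Z$. ∎

The next lemma will bound the length of certain chains of nested pockets.

**Lemma 3.3.** *Let $z_1,\dots,z_h$ be distinct vertices of $G$. Suppose that for each $p<h$ there is $e(p)$, with $p<e(p)\le h$, such that the neighbours of $z_p$ among $z_{p+1},\dots,z_h$ are exactly $z_{p+1},\dots,z_{e(p)}$. Then $h\le L$.*

*Proof.* Form a tree on $\{1,\dots,h\}$, rooted at $h$, in which the parent of $p$ is $e(p)$. The vertices $z_p,z_{e(p)},z_{e(e(p))},\dots,z_h$ form an induced path, so the tree has depth at most $t-2$.

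A node together with its children indexes a clique of $G$, so each node has at most $\omega-1$ children. Hence $h\le\sum_{i=0}^{t-2}(\omega-1)^i\le\omega^{t-2}$. ∎

We will prove statements of the following form by induction on $r$. Here $\tau$ and $a$ are positive integers.

> **$T(r,\tau,a)$.** Whenever $X\subseteq Y\subseteq B\subseteq V(G)$, the set $Y$ is $r$-closed in $B$, and $\chi(X)>a$, there is a $\tau$-pocket $(Z,M)$ of $B$ such that $M\subseteq X$, $Z\subseteq Y$, and $Z$ is $r$-closed in $B$.

## 4. The colouring lemma

**Lemma 4.1.** *Suppose that $T(r,\tau,a)$ holds, where $\tau\ge\sigma$. Let $X\subseteq B\subseteq V(G)$. Suppose that for every $X'\subseteq X$ with $\chi(X')>\lambda a$, there is a set $Z$ that is $r$-closed in $B$ and satisfies*
$$a<\chi(Z\cap X')\le\lambda a.$$
*Then $\chi(X)\le\theta a$.*

*Proof.* In this proof, "pocket" means $\tau$-pocket of $B$. We write $N(Y)$ and $N[Y]$ for $N_B(Y)$ and $N_B[Y]$.

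We build two sequences of pockets. The first is a scaffold, which limits how much of $X$ is under consideration at any time. The second divides $X$ into small pieces, sorted into layers. We colour each layer using (∗), and bound the number of layers using Lemma 3.3.

**Step 1: the scaffold.**

Put $X_0=X$. While $\chi(X_{j-1})>\lambda a$, take $Z$ as in the hypothesis for $X'=X_{j-1}$, and apply $T(r,\tau,a)$ to $Z\cap X_{j-1}\subseteq Z\subseteq B$. This gives a pocket $(Z_j,Q_j)$ such that
$$Z_j\text{ is $r$-closed in }B,\qquad Q_j\subseteq X_{j-1},\qquad\chi(Z_j\cap X_{j-1})\le\lambda a.$$
Put $X_j=X_{j-1}\setminus Z_j$. Since $Q_j\ne\emptyset$, the process stops, say at $X_n$ with $\chi(X_n)\le\lambda a$.

Put $W_j=Z_1\cup\dots\cup Z_j$, with $W_0=\emptyset$. Then $X_j=X\setminus W_j$. Also $Q_j\cap W_{j-1}=\emptyset$, so the sets $Z_j$ are distinct and the sets $Q_j$ are pairwise disjoint.

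**Claim 1.** *Let $0\le j\le n$ and $R\subseteq B$. If $\chi(R\cap Z_i)\le a$ for all $1\le i\le j$, then $\chi(R\cap W_j)\le Ka$.*

Let $I$ index the inclusion-maximal sets among $Z_1,\dots,Z_j$. These sets cover $W_j$. Let $\Pi$ be the graph on $I$ in which distinct $i,i'$ are adjacent when $Z_i$ touches $Z_{i'}$.

Suppose that $i<i'$ are adjacent. Since $Z_i\not\subseteq Z_{i'}$, Lemma 3.2(1) gives $\chi(Q_{i'}\setminus N[Z_i])\le\tau$. Moreover, $Q_{i'}$ is disjoint from $Z_i$. So, apart from a set of chromatic number at most $\tau$, all vertices of $Q_{i'}$ lie in $N(Z_i)$ and are therefore $\tau$-dense to $Q_i$.

It follows that $(Q_i:i\in I)$, in decreasing order of index, is a $(\tau,\Lambda\tau)$-model of $\Pi$. By (∗), $\Pi$ is $K$-colourable. Within each colour class the sets $Z_i$ are pairwise anticomplete, so their union meets $R$ in a set of chromatic number at most $a$. This proves Claim 1.

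**Step 2: pieces and layers.**

We construct pockets $(Y_m,M_m)$ for $m=1,2,\dots$. Each has a *layer* $\ell_m\ge1$ and a *piece* $U_m\subseteq Y_m\cap X$. At any time, $R$ denotes the set of vertices of $X$ that are not yet in a piece.

The construction has phases $j=1,\dots,n$. During phase $j$, call a pocket $(Y,M)$ *eligible* if:

- **(E1)** $Y\subseteq W_j$ and $M\subseteq R$;
- **(E2)** every previously chosen pocket $(Y_i,M_i)$ with $\chi(M_i\cap Y)>\tau$ satisfies $Y_i\subseteq Y$.

If no pocket is eligible, the phase ends. Otherwise, let the next pocket $(Y_m,M_m)$ be an eligible one with $Y_m$ inclusion-minimal. For each $\ell\ge1$, define
$$D_\ell(m)=\bigcup\{\,N(Y_i):\ i<m,\ \ell_i=\ell,\ Y_i\subseteq Y_m\,\}.$$
Let $\ell_m$ be the least $\ell\ge1$ with $\chi(M_m\setminus D_\ell(m))\ge\lambda\tau/2$. It exists because $D_\ell(m)$ is empty for large $\ell$. Put
$$C_m=M_m\setminus D_{\ell_m}(m),\qquad U_m=(Y_m\cap R)\setminus D_{\ell_m}(m).$$
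Remove $U_m$ from $R$, and continue the phase.

Since $\emptyset\ne C_m\subseteq U_m$, every phase ends. The pieces are pairwise disjoint.

**Claim 2.** *Every piece has chromatic number at most $(K+\lambda)a$, and so does the final set $R$.*

We first show that at the end of phase $j$, we have $\chi(R\cap Z_i)\le a$ for all $i\le j$. Suppose that this fails for some $i$. Then $T(r,\tau,a)$ gives a pocket $(Y,M)$ with $Y\subseteq Z_i$ and $M\subseteq R$, so (E1) holds.

If a previously chosen pocket $(Y_m,M_m)$ violates (E2), replace $Y$ by the strictly larger set $Y\cup Y_m$. By Lemma 3.2(2), the new set is connected and $N(Y\cup Y_m)\subseteq N(Y)$, so it still forms a pocket with $M$. Condition (E1) is preserved because $Y_m\subseteq W_j$. Repeating this, we reach an eligible pocket, although the phase has ended. This is a contradiction.

By Claim 1, $\chi(R\cap W_j)\le Ka$ at the end of phase $j$, and at all later times. A piece chosen in phase $j$ is contained in
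$$R\cap W_j\subseteq(R\cap W_{j-1})\cup(Z_j\cap X_{j-1}),$$
where $R$ is taken just before the piece is removed. So the piece has chromatic number at most $Ka+\lambda a$. The final set $R$ is contained in $(R\cap W_n)\cup X_n$, and satisfies the same bound. This proves Claim 2.

**Claim 3.** *For each $\ell$, the union of the pieces in layer $\ell$ has chromatic number at most $K(K+\lambda)a$.*

First observe that if $i<m$, then $Y_m$ is not a proper subset of $Y_i$. Otherwise $(Y_m,M_m)$ was already eligible when $(Y_i,M_i)$ was chosen, because $R$ only shrinks and (E2) only gains conditions. This would contradict the minimality of $Y_i$.

Define a graph $\Pi$ on $\{m:\ell_m=\ell\}$ by making $i<m$ adjacent when $Y_i$ touches $Y_m$ and $Y_i\not\subseteq Y_m$.

*If $i<m$ are nonadjacent, then $U_i$ and $U_m$ are anticomplete.* This is clear if $Y_i$ does not touch $Y_m$. Otherwise $Y_i\subseteq Y_m$, and then
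$$N(Y_i)\cup D_\ell(i)\subseteq D_\ell(m).$$
Every vertex of $Y_i$ that remains in $R$ after step $i$ belongs to $D_\ell(i)$. Hence $U_m$ is disjoint from both $Y_i$ and $N(Y_i)$, while $U_i\subseteq Y_i$.

*If $i<m$ are adjacent, then $\chi(C_i\setminus N(Y_m))\le2\tau$.* By the first observation, $Y_m\not\subseteq Y_i$. So Lemma 3.2(1) gives $\chi(M_i\setminus N[Y_m])\le\tau$. Since $Y_i\not\subseteq Y_m$, condition (E2) gives $\chi(M_i\cap Y_m)\le\tau$. Adding these two bounds proves the assertion.

Every vertex of $N(Y_m)$ is $\tau$-dense to $C_m$, and $\chi(C_m)\ge\lambda\tau/2\ge\Lambda\tau$. So $(C_m:\ell_m=\ell)$, in increasing order of index, is a $(\tau,\Lambda\tau)$-model of $\Pi$. By (∗), $\Pi$ is $K$-colourable. The pieces in each colour class are pairwise anticomplete, so Claim 3 follows from Claim 2.

**Claim 4.** *Every layer $\ell_m$ is at most $L$.*

If $\ell_m\ge2$, then the minimality of $\ell_m$ gives
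$$\chi\big(M_m\cap D_{\ell_m-1}(m)\big)>\lambda\tau/2\ge L\tau.\tag{2}$$
In particular, layer $\ell_m-1$ is also used. So if the claim fails, there is an index $m_1$ with $\ell_{m_1}=L+1$.

For $p=1,\dots,L+1$ we choose an index $m_p$ of layer $L+2-p$ and a vertex $z_p\in M_{m_p}$, such that:

- **(a)** $z_p$ is adjacent to every $z_q$ with $q<p$ and $z_q\in N(Y_{m_p})$;
- **(b)** if $p\le L$, then $Y_{m_{p+1}}\subseteq Y_{m_p}$ and $z_p\in N(Y_{m_{p+1}})$.

Suppose that $m_p$ and $z_1,\dots,z_{p-1}$ have been chosen. Each vertex $z_q$ in (a) is $\tau$-dense to $M_{m_p}$. So (a) rules out a subset of $M_{m_p}$ with chromatic number at most $L\tau$.

If $p\le L$, then by (2) we can choose $z_p\in M_{m_p}\cap D_{\ell_{m_p}-1}(m_p)$ satisfying (a). The definition of $D_{\ell_{m_p}-1}(m_p)$ then supplies $m_{p+1}$ satisfying (b). If $p=L+1$, then a suitable $z_p$ exists because $\chi(M_{m_p})\ge\lambda\tau>L\tau$.

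Let $q<p$. By (b), $z_q\notin Y_{m_p}$, whereas $z_p\in Y_{m_p}$. So the chosen vertices are distinct. Consecutive ones are adjacent, by (a) and (b).

Finally, suppose that $q<p'<p$ and that $z_q$ is adjacent to $z_p$. Since $z_p\in Y_{m_{p'}}$ and $z_q\notin Y_{m_{p'}}$, we have $z_q\in N(Y_{m_{p'}})$. So $z_q$ is adjacent to $z_{p'}$, by (a).

Thus $z_1,\dots,z_{L+1}$ satisfy the hypothesis of Lemma 3.3, which is impossible. This proves Claim 4.

The set $X$ is the union of the pieces and the final set $R$. By Claims 2, 3 and 4,
$$\chi(X)\le(LK+1)(K+\lambda)a\le2LK\cdot3\Lambda KL\cdot a=\theta a.$$
This proves Lemma 4.1. ∎

## 5. Proof of the transference theorem

**Lemma 5.1.** *If $T(r,\tau,a)$ holds and $\tau\ge\sigma$, then $T(r+1,a,\theta a)$ holds.*

*Proof.* Let $X\subseteq Y\subseteq B$, where $Y$ is $(r+1)$-closed in $B$ and $\chi(X)>\theta a$. Apply Lemma 4.1 with $Y$ in place of $B$. Its conclusion fails, so there is $X'\subseteq X$ with $\chi(X')>\lambda a$ such that
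$$\text{no set $Z$ that is $r$-closed in $Y$ satisfies }a<\chi(Z\cap X')\le\lambda a.\tag{3}$$

Choose an inclusion-minimal set $Z$ that is $r$-closed in $Y$ and has $\chi(Z\cap X')>a$. Such a set exists, since $Y$ itself qualifies. Put $M=Z\cap X'$. By (3), $\chi(M)>\lambda a$.

Every component of $G[Z]$ is $r$-closed in $Y$, by Lemma 3.1(1) and (2). One of these components meets $X'$ in a set of chromatic number $\chi(M)$. So $G[Z]$ is connected, by minimality. By the same two parts of Lemma 3.1, $Z$ is $(r+1)$-closed in $B$.

Let $v\in N_B(Z)$. By Lemma 3.1(3), the set $Z\setminus N(v)$ is $r$-closed in $Z$, and hence in $Y$. It is a proper subset of $Z$, so minimality gives $\chi(M\setminus N(v))\le a$.

Thus $(Z,M)$ is an $a$-pocket of $B$, with $M\subseteq X$, with $Z\subseteq Y$, and with $Z$ being $(r+1)$-closed in $B$. ∎

*Proof of Theorem 1.3.* We first check $T(2,\sigma,\theta\sigma)$. A set $Y$ that is 2-closed in $B$ is a union of components of $G[B]$. If $X\subseteq Y$ and $\chi(X)>\theta\sigma$, then one of these components $Z$ has $\chi(Z\cap X)>\theta\sigma\ge\lambda\sigma$. Since $N_B(Z)=\emptyset$, the pair $(Z,Z\cap X)$ is the required pocket.

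By Lemma 5.1 and induction, $T(r,\theta^{r-2}\sigma,\theta^{r-1}\sigma)$ holds for every $r\ge2$.

Take $r=t$ and $a=\theta^{t-1}\sigma$. Since $G$ is $P_t$-free, every subset of $V(G)$ is $t$-closed in $V(G)$. Every set $X'$ with $\chi(X')>\lambda a$ has a subset $Z$ with $\chi(Z)=a+1\le\lambda a$, obtained by deleting vertices one at a time. So Lemma 4.1 applies with $X=B=V(G)$, and gives
$$\chi(G)\le\theta a=\theta^t\sigma=\left(6\Lambda K^2\omega^{2t-4}\right)^t\sigma.$$
This proves Theorem 1.3, and with it Theorems 1.1 and 1.2. ∎

## References

1. N. Alon, J. Pach and J. Solymosi, Ramsey-type theorems with forbidden subgraphs, *Combinatorica* 21 (2001).
2. M. Chudnovsky, L. Cook, J. Davies and S. Oum, Reuniting χ-boundedness with polynomial χ-boundedness, *J. Combin. Theory Ser. B* 176 (2026).
3. L. Esperet, L. Lemoine, F. Maffray and G. Morel, The chromatic number of $\{P_5,K_4\}$-free graphs, *Discrete Math.* 313 (2013).
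4. J. Fox, J. Pach and A. Suk, Erdős–Hajnal conjecture for graphs with bounded VC-dimension, *Discrete Comput. Geom.* 61 (2019).
5. S. Gravier, C. T. Hoàng and F. Maffray, Coloring the hypergraph of maximal cliques of a graph with no long path, *Discrete Math.* 272 (2003).
6. A. Gyárfás, Problems from the world surrounding perfect graphs, *Zastos. Mat.* 19 (1987).
7. S. Huang, Y. Zhou and Y. Zhou, A quasi-polynomial χ-bound for $P_6$-free graphs, arXiv:2610.33407.
8. S. Huang, Y. Zhou and Y. Zhou, The Erdős–Hajnal property for paths, arXiv:2611.01963.
9. S. Hajebi, Bull-free graphs and χ-boundedness, *Innov. Graph Theory* 3 (2026).
10. T. H. Nguyen, On polynomially high-chromatic pure pairs, arXiv:2504.21127.
11. T. H. Nguyen, Polynomial χ-boundedness for excluding $P_5$, arXiv:2512.24907.
12. T. H. Nguyen, Erdős–Hajnal for excluding paths, arXiv:2610.24887.
13. T. H. Nguyen and S. Oum, Ramsey-type χ-bounds for χ-bounded graph classes, arXiv:2605.08848.
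14. T. Nguyen, A. Scott and P. Seymour, Induced subgraph density. V. All paths approach Erdős–Hajnal, arXiv:2307.15032.
15. S. Oum, Coloring graphs with no long induced path, arXiv:2609.08847.
16. A. Scott, P. Seymour and S. Spirkl, Polynomial bounds for chromatic number. IV. A near-polynomial bound for excluding the five-vertex path, *Combinatorica* 43 (2023).
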